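# Subpolynomial growth of Sobolev norms for large solutions of generalized KdV and nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the non-integrable power-type generalized KdV equations on $\mathbb R$ and a class of energy-subcritical Schrödinger equations on $\mathbb R^d$, $d\le 3$. For every solution bounded in $H^1$, we show that each higher Sobolev norm grows at most like $\exp(C\sqrt{\log t})$. For analytic data, the radius of analyticity stays above $c\exp(-C\sqrt{\log t})$. No assumption is made on the sign of the nonlinearity, the size or localization of the data, or scattering. The previous general bounds were powers of $t$.

## 1. Introduction

We study the equations

$$u_t+u_{xxx}+\partial_x f(u)=0,\qquad x\in\mathbb R,\quad u\text{ real},\quad f(u)=\sum_{k=4}^p c_ku^k, \tag{K}$$

$$iu_t+\Delta u=f(u),\qquad x\in\mathbb R^d,\quad f(u)=\sum_{k\le p,\ k\text{ odd}}c_k|u|^{k-1}u. \tag{S}$$

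The $c_k$ are arbitrary real numbers. In (S) we require $k\ge5$ if $d=1$, $k\ge3$ if $d=2$, and $k=p=3$ if $d=3$.

Conservation of mass and energy often bounds the $H^1$ norm. The growth of the $H^s$ norms, $s>1$, then measures the transfer of energy to high frequencies. A basic question is whether this growth is slower than every power of $t$. Bourgain conjectured this for the periodic Schrödinger equation [3]. We answer the corresponding question on Euclidean space for (K) and (S).

### Previous results

Polynomial bounds go back to Bourgain [1] and Staffilani [18]. For the cubic equation on $\mathbb R^2$, Colliander, Delort, Kenig and Staffilani [6] obtained $t^{2(s-1)/3+}$. Planchon, Tzvetkov and Visciglia [16] point out that this bound remains nontrivial for focusing solutions bounded in $H^1$, since these need not scatter. Recent bounds for related Euclidean models are also polynomial [11].

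Better bounds are known for linear equations with smooth potentials [2], for integrable equations, and for solutions that scatter (see the discussion in [11]). To our knowledge, only polynomial bounds were known for general $H^1$-bounded solutions in the cases of (K) and (S) that admit solitons.

The known lower bounds for the radius of spatial analyticity are also algebraic. Improving on Bona, Grujić and Kalisch [4], Selberg and Tesfahun [19] obtained $t^{-2}$ for the quartic KdV equation. Baldasso and Correia [22] obtained $t^{-1/2-}$ for defocusing pure powers in (K) and in the one-dimensional case of (S).

### New results

Throughout, $u\in C([0,T];H^1)$ solves (K) or (S) in the sense of distributions, $u_0=u(0)$, and
$$\sup_{0\le t\le T}\|u(t)\|_{H^1}\le K.$$
Negative times follow by symmetry.

**Theorem 1.** *There is $C=C(f,d,K)$ such that, with $M(T)=\exp\big(C\sqrt{\log(2+T)}\big)$, for every real $s>1$,*
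$$\sup_{0\le t\le T}\|u(t)\|_{H^s}\le C_s\big(\|u_0\|_{H^s}+M(T)^{s-1}\big).$$
*Here $C_s$ depends only on $s,f,d,K$. In particular, a global $H^1$-bounded solution with $u_0\in H^s$ satisfies $\|u(t)\|_{H^s}=O(t^\varepsilon)$ as $t\to\infty$, for every $\varepsilon>0$.*

**Theorem 2.** *Suppose also that $X=\|e^{\sigma_0|\nabla|}u_0\|_{H^1}<\infty$ for some $\sigma_0>0$. There are $c,C'>0$, depending only on $f,d,K,\sigma_0,X$, such that*
$$\sup_{0\le t\le T}\|e^{\sigma|\nabla|}u(t)\|_{L^2}\le C'\qquad\text{for }\sigma=c/M(T).$$

The $H^1$ bound is automatic for the quartic KdV equation, $f=u^4$, and for the planar cubic–quintic equation, $f=-|u|^2u+|u|^4u$. For these equations the theorems hold for data of any size and for all times. They also cover every $H^1$-bounded solution of the focusing cubic equation on $\mathbb R^2$ and $\mathbb R^3$.

We do not prove uniform bounds. We also do not treat the torus, or quadratic and cubic terms in one dimension.

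### Method

The starting point is the proof of propagation of regularity by Kenig, Linares, Ponce and Vega [14], which builds on Kato [12] and on Isaza, Linares and Ponce [10]. They make an energy estimate with a monotone moving weight $\chi(x+vt)$. The motion of the weight costs less than the smoothing it produces, and the smoothing obtained at one step of an induction pays for the errors at the next.

We use this scheme with a weight carried by the solution: $\chi(t,x_1)$ is the low-frequency mass, or energy, to the left of $x_1$. Much higher frequencies outrun this weight, which gives a smoothing estimate exactly where the solution is large. In each step of our induction, the frequency threshold $N$ is multiplied by a constant, while the time of validity is multiplied by $N^\delta$. After $j$ steps the frequency is about $e^{Cj}$ and the time is about $e^{cj^2}$.

Solution-dependent weights come from interaction Morawetz estimates [7, 21, 17, 9], and induction on frequency is used in Dodson's long-time Strichartz estimates [23]. The closest argument is that of Su and Zhao [20]. They pair high-frequency mass with low-frequency energy across hyperplanes and induct on frequency, to prove scattering for the defocusing cubic equation in $H^s(\mathbb R^3)$, $s>1/2$. Their induction starts from the defocusing Morawetz bound. No such bound exists in the presence of solitons, so we start from unit time intervals and lengthen them at each step.

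## 2. Linear estimates

### Notation

Let $S(t)=e^{-t\partial_x^3}$ for (K) and $S(t)=e^{it\Delta}$ for (S). Put
$$(\alpha,\beta)=(\tfrac12,1)\ \text{ for (K)},\qquad(\alpha,\beta)=(1,\tfrac12)\ \text{ for (S)}.$$
The *spectrum* of a function is the support of its spatial Fourier transform.

Let $q=2^{1/8}$. Unless stated otherwise, $\lambda,\mu,N,L$ range over $1,q,q^2,\dots$. Fix a smooth radial function $0\le\varphi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge q$. Let $P_{\le\lambda}$ have symbol $\varphi(\xi/\lambda)$, and let $P_\lambda=P_{\le\lambda}-P_{\le\lambda/q}$. Then $P_\lambda$ localizes to
$$\Omega_\lambda=\{\lambda/q\le|\xi|\le q\lambda\}.$$

A constant $R\ge320p$ will be fixed in Section 4. Put $C_0=8pR$, and let $\Gamma$ be the least power of $q$ with $\Gamma\ge2pC_0$. Implicit constants may depend on $f,d,K,R$, but never on frequencies or time intervals. Constants in $\lesssim_0$ are also independent of $R$. We write $\lambda^{a+}$ for a bound $C_\varepsilon\lambda^{a+\varepsilon}$ valid for every $\varepsilon>0$.

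Let $I\subset[0,T]$ be a compact interval. The pair $(N,I)$ is *admissible* if
$$N\ge3,\qquad\log(2+|I|)\le(\log N)^3.$$
In Sections 2–4 we fix an admissible pair. Space-time norms are taken over $I\times\mathbb R^d$.

### Free waves

If $\phi$ has spectrum in $\Omega_\lambda$, the Strichartz estimates [5, 15] and Bernstein's inequality give
$$\|S\phi\|_{L^6_{t,x}}\lesssim\|\phi\|_2\quad(d=1),\qquad\|S\phi\|_{L^4_{t,x}}\lesssim\lambda^{1/4}\|\phi\|_2\quad(d=2,3).\tag{2.1}$$

For $d=1$, let $\omega(\xi)=\xi^3$ for (K) and $\omega(\xi)=-\xi^2$ for (S). If $|\omega'(\xi)-\omega'(\eta)|\gtrsim\lambda^{2\beta}$ for $\xi,\eta$ in the spectra of $\phi,\psi$, then
$$\|S\phi\,S\psi\|_{L^2_{t,x}}\lesssim\lambda^{-\beta}\|\phi\|_2\|\psi\|_2.\tag{2.2}$$
This follows from Plancherel's theorem. Indeed, on these sets the map $(\xi,\eta)\mapsto(\xi+\eta,\omega(\xi)+\omega(\eta))$ is at most two-to-one and has Jacobian $|\omega'(\xi)-\omega'(\eta)|$.

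### The variation norm

For right-continuous $v:I\to L^2$, put $\tilde v(t)=S(-t)v(t)$ and
$$\|v\|_V=\sup_I\|v(t)\|_2+\sup_{t_0<\dots<t_n}\Big(\sum_j\|\tilde v(t_j)-\tilde v(t_{j-1})\|_2^2\Big)^{1/2}.$$
An *atom* is a finite sum $a=\sum_j1_{[t_{j-1},t_j)}S(t)\phi_j$ with $\sum_j\|\phi_j\|_2^2\le1$. It satisfies $\|a\|_V\le3$.

Let $\mathcal DF(t)=\int_{\min I}^tS(t-t')F(t')\,dt'$. Duality in $\ell^2(L^2)$ gives
$$\|\mathcal DF\|_V\le2\sup_{a\text{ atom}}\Big|\iint F\bar a\Big|.\tag{2.3}$$

The following transference lemma is standard; see Hadac, Herr and Koch [8]. We include the proof.

**Lemma 3.** *Let $v$ have spectrum in a set $\Omega$, and let $\phi$ range over functions with spectrum in $\Omega$.*

*(a) If $2<r<\infty$ and $\|S\phi\|_{L^r_{t,x}}\le B\|\phi\|_2$, then $\|v\|_{L^r_{t,x}}\lesssim_r B\|v\|_V$.*

*(b) Let $|\cdot|_t$ be a measurable family of seminorms with $|\phi|_t\le H\|\phi\|_2$ and $\int_I|S(t)\phi|_t^2\,dt\le B^2\|\phi\|_2^2$. Then*
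$$\Big(\int_I|v(t)|_t^2\,dt\Big)^{1/2}\lesssim B\log\big(2+H|I|^{1/2}/B\big)\|v\|_V.$$

*Proof.* Let $\|v\|_V=1$. Stop each time $\tilde v$ has moved by $2^{-j}$, and freeze $\tilde v$ between stopping times. This gives a piecewise free wave $v_j$, with at most $4^j+1$ steps, such that $\|v-v_j\|_{L^\infty L^2}\le2^{-j}$.

Put $v_{-1}=0$. Then $v_j-v_{j-1}$ has $O(4^j)$ steps, each of $L^2$ norm $O(2^{-j})$. In (a) it contributes $O(B4^{j/r}2^{-j})$, which is summable. In (b) each difference contributes $O(B)$, while $v-v_j$ contributes at most $H|I|^{1/2}2^{-j}$. Stop when the latter is at most $B$. ∎

### The smoothing seminorm

Write $x=(x_1,x')$. When $d=1$, integration in $x'$ is omitted. For a function $g(t,x)$ define
$$m_g=|g|^2\ \text{ for (K)},\qquad m_g(t,x_1)=\int(|g|^2+|\nabla g|^2)\,dx'\ \text{ for (S)},$$
and
$$B_\lambda(g)^2=\sup\iint m_g(t,x_1)\,|S(t)\phi(x)|^2\,dx\,dt.$$
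The supremum is over complex $\phi$ with $\|\phi\|_2\le1$ and spectrum in $\Omega_\lambda\cap\{|\xi_1|\ge\lambda/2\}$, and over the choice of which coordinate is called $x_1$. These $d$ frequency sets cover $\Omega_\lambda$, since $q\sqrt3<2$. The quantity $B_\lambda$ is a seminorm invariant under spatial translations.

If $g$ has spectrum in $\{|\xi|\le q\mu\}$ and $\lambda\ge\max(8\mu,N)$, then
$$B_\lambda(g)\lesssim\lambda^{-\beta+}\mu^\alpha\|g\|_V.\tag{2.4}$$
To see this, first let $g=S\psi$. For $d=1$, (2.2) gives $B_\lambda(g)\lesssim\lambda^{-\beta}\mu^\alpha\|\psi\|_2$. For $d\ge2$, the operator $e^{it\Delta_{x'}}$ is unitary on each hyperplane $x_1=\text{const}$, so it can be removed from both waves. Applying (2.2) for fixed transverse variables and integrating gives the same bound. Lemma 3(b), with $H\lesssim\mu^{\alpha+1/2}$, and admissibility now give (2.4).

## 3. Multilinear estimates

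A *piece of frequency $\mu>N$* is a function $g$ with spectrum in $\Omega_\mu$ and finite norm
$$[g]=\mu^\alpha\|g\|_V.$$
A *piece of frequency $N$* is a function $g\in C(I;H^1)$ with spectrum in $\{|\xi|\le qN\}$ and finite norm
$$[g]=\|g\|_{L^\infty H^1}+\sup_{\lambda\ge RN}\lambda^{\beta-1/10}B_\lambda(g).$$
The lowest piece is not required to disperse.

For $v\in C(I;H^1)$, put $v^N=P_{\le N}v$ and $v^\mu=P_\mu v$ for $\mu>N$. Define
$$\|v\|_{Y_N(I)}=\sup_{\mu\ge N}[v^\mu],\qquad\tau_\lambda(v)=\sup_{\mu\ge\lambda}[v^\mu]\quad\text{for real }\lambda>N.$$

Let $g$ be a piece of frequency $\mu$. Its norm is translation invariant, and $\partial_i g$ is the convolution of $g$ with a kernel of $L^1$ norm $O(\mu)$. Hence
$$[\partial_i g]\le C\mu[g].\tag{3.1}$$
Bernstein's inequality gives
$$\|g\|_{L^\infty_{t,x}}\lesssim\mu^{0+}[g]\quad(d\le2),\qquad\|g\|_{L^\infty_{t,x}}\lesssim\mu^{1/2}[g]\quad(d=3).\tag{3.2}$$
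By the definition if $\mu=N$, and by (2.4) otherwise,
$$B_\lambda(g)\lesssim\lambda^{-\beta+1/10}[g]\qquad\text{for }\lambda\ge\max(RN,8\mu).\tag{3.3}$$

If $h$ is a piece of frequency $\lambda\ge R\mu$, then
$$\|gh\|_{L^2_{t,x}}\lesssim\lambda^{-7/5+}[g][h].\tag{3.4}$$
Indeed, since $d-1\le2$, Cauchy–Schwarz in the transverse frequency gives $|g(t,x)|^2\lesssim(\log\mu)\,m_g(t,x_1)$. Split $\phi$, with spectrum in $\Omega_\lambda$, among the $d$ directions. Then (3.3) gives
$$\|gS\phi\|_{L^2_{t,x}}\lesssim\lambda^{-\beta+1/10+}[g]\|\phi\|_2.$$
Lemma 3(b), (3.2) and $\alpha+\beta=3/2$ yield (3.4).

Let $n_0=5$ for (K), $n_0=6$ for (S) with $d=1$, and $n_0=4$ otherwise.

**Lemma 4.** *Let $n_0\le n\le2p$. Let $g_1,\dots,g_n$ be pieces of frequencies $\lambda_1\ge\dots\ge\lambda_n$, with $\lambda_1\ge C_0N$. One of the following holds, the choice depending only on the frequencies.*

*(I) We have $\|g_1\cdots g_n\|_{L^1_{t,x}}\lesssim\lambda_1^{-11/4+\kappa}\prod_j[g_j]$, where $\kappa=0$ if $d\le2$ and $\kappa=(n-4)/2$ if $d=3$.*

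*(II) We have $|\pm\xi^{(1)}\pm\dots\pm\xi^{(n)}|\ge\lambda_1/10$ for all signs and all $\xi^{(j)}$ in the spectrum of $g_j$.*

*Proof.* Normalize $[g_j]=1$. If $\lambda_2\le\lambda_1/(8p)$, then (II) holds by the triangle inequality.

Otherwise $\lambda_2\sim\lambda_1$ and $\lambda_2>RN$. Call $g_j$ *large* if $\lambda_j>\lambda_2/R$. A large piece has frequency greater than $N$ and comparable to $\lambda_1$. By (2.1) and Lemma 3(a), it satisfies
$$\|g_j\|_{L^6_{t,x}}\lesssim\lambda_1^{-1/2}\quad(d=1),\qquad\|g_j\|_{L^4_{t,x}}\lesssim\lambda_1^{-3/4}\quad(d=2,3).$$
If $g_j$ is not large, then (3.4) applies to $g_1g_j$ and to $g_2g_j$.

To prove (I), it suffices to find two disjoint groups of factors whose products each have $L^2_{t,x}$ norm $\lesssim\lambda_1^{-7/5+}$. The remaining factors are then bounded by (3.2), and $14/5>11/4$. We choose the groups as follows.

- If $d\ge2$, take $g_1g_3$ and $g_2g_4$.
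- If $d=1$ and $g_4$ is not large, take $g_1g_4$ and $g_2g_5$.
- If $d=1$, $g_4$ is large and $g_n$ is not, take $g_1g_n$ and $g_2g_3g_4$.
- If $d=1$, all pieces are large and $n\ge6$, take $g_1g_5g_6$ and $g_2g_3g_4$.

There remains (K) with $n=5$ and all pieces large. If $\lambda_5\le q^{-3}\lambda_1$, then (2.2) and two applications of Lemma 3(b) give $\|g_1g_5\|_{L^2_{t,x}}\lesssim\lambda_1^{-2+}$. Take $g_1g_5$ and $g_2g_3g_4$.

Otherwise every $|\xi^{(j)}|$ lies in $[a,\sqrt2\,a]$, where $a=q^{-3}\lambda_1$. At least three of the five summands have the same sign. The sum therefore has modulus at least $(3-2\sqrt2)a>\lambda_1/10$, which is (II). ∎

For a degree $k$ occurring in $f$, let $\mathcal N(v_1,\dots,v_k)$ denote $\partial_x(v_1\cdots v_k)$ for (K), and $v_1\bar v_2v_3\cdots\bar v_{k-1}v_k$ for (S).

**Lemma 5.** *For $\lambda\ge C_0N$ and $v_1,\dots,v_k$ with finite $Y_N(I)$ norms,*
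$$\lambda^\alpha\|P_\lambda\mathcal D\mathcal N(v_1,\dots,v_k)\|_V\lesssim\lambda^{-1/2}\sum_j\tau_{\lambda/(2p)}(v_j)\prod_{i\ne j}\|v_i\|_{Y_N(I)}.$$

*Proof.* By (2.3), we must integrate the product of the $v_j$, with the appropriate conjugations, against $\bar h$. Here $h=\lambda^{1/2}\partial_xP_\lambda a$ for (K), $h=\lambda P_\lambda a$ for (S), and $a$ is an atom. In both cases $h$ is a piece of frequency $\lambda$ with $[h]\lesssim\lambda^2$.

Expand each $v_j$ into pieces. This is legitimate because the $k$-fold product is continuous from $(H^1)^k$ to $L^2$. In a nonzero term, some $v_j$ has frequency at least $\lambda/(2p)$.

Apply Lemma 4 to the $k+1$ factors, noting that $\kappa=0$. Terms of type (II) integrate to zero. There are $O((\log\lambda_1)^p)$ tuples with largest frequency $\lambda_1$, and
$$\lambda^2\sum_{\lambda_1\ge\lambda}\lambda_1^{-11/4}(\log\lambda_1)^p\lesssim\lambda^{-1/2}.\qquad∎$$

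## 4. Smoothing with a weight carried by the solution

The next proposition is the inductive step. It shows that a moderately large bound at the threshold $N$ becomes a fixed bound at the threshold $\Gamma N$.

**Proposition 6.** *There are $R$ and $C_*\ge1$, depending only on $f,d,K$, with the following property. If $(N,I)$ is admissible and $D=\|u\|_{Y_N(I)}<\infty$, then*
$$\|u\|_{Y_{\Gamma N}(I)}\le C_*\big(1+N^{-1/2}(1+D)^{2p}\big).$$

*Proof.* Put $L=\Gamma N$ and $Q=1+N^{-1/2}(1+D)^{2p}$. For $\lambda>L$, Duhamel's formula and Lemma 5 give
$$\lambda^\alpha\|P_\lambda u\|_V\lesssim K+\lambda^{-1/2}(1+D)^p\lesssim Q.$$
Let $P=P_{\le L}$ and $w=Pu$. Since $\|w(t)\|_{H^1}\le K$, it remains to prove
$$\lambda^{2\beta}B_\lambda(w)^2\lesssim Q\qquad\text{for }\lambda\ge RL.\tag{4.1}$$

Fix a coordinate $x_1$. The symbol $\mathcal A$ denotes convolution in $x_1$ with a time-independent probability measure, which may change at each occurrence. Suppose $g$ has spectrum in $\{|\xi|\lesssim_0L\}$. Writing derivatives as convolutions and using Jensen's inequality gives
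$$\int|\partial^\gamma g|^2\,dx'\lesssim_0L^{2|\gamma|}\,\mathcal A\!\int|g|^2\,dx',\qquad|\gamma|\le2.\tag{4.2}$$

**Step 1: the weight.** Let $E=Pf(u)-f(w)$. Then $w\in C^1(I;H^\infty)$ solves the original equation with $f(w)+E$ in place of the nonlinearity $f(w)$. Direct calculation gives a balance law
$$\partial_t\rho+\operatorname{div}j=r.$$
For (K), with $F'=f$ and $F(0)=0$,
$$\rho=w^2,\qquad j=(w^2)_{xx}-3w_x^2+2wf(w)-2F(w),\qquad r=-2wE_x.$$
For (S), with any constant $C_1$,
$$\begin{aligned}
\rho&=|\nabla w|^2+\sum_k\frac{2c_k}{k+1}|w|^{k+1}+C_1|w|^2,\\
j&=2\operatorname{Im}\big((\Delta w-f(w))\nabla\bar w+C_1\bar w\nabla w\big),\\
r&=2\operatorname{Im}\big(\nabla\bar w\cdot\nabla E+(\overline{f(w)}+C_1\bar w)E\big).
\end{aligned}$$

We choose $C_1$ so that $\rho$ is coercive on each hyperplane. The trace theorem gives
$$\sup_{x_1}\|g\|_{L^a_{x'}}\lesssim_0\|g\|_{H^1},\tag{4.3}$$
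for $a=4$ if $d=3$, and for each fixed $a\in[2,\infty)$ if $d\le2$. By Hölder's inequality and the Gagliardo–Nirenberg inequality in $x'$,
$$\int|w|^{k+1}dx'\le\|w\|_{L^{2k-2}_{x'}}^{k-1}\|w\|_{L^4_{x'}}^2\le\varepsilon\int|\nabla w|^2dx'+C_{\varepsilon,K}\int|w|^2dx'.$$
So we can choose $C_1=C_1(f,d,K)$ with $\int\rho\,dx'\ge\frac12m_w$.

Define
$$\chi(t,x_1)=\int_{y_1<x_1}\rho(t,y)\,dy.$$
With primes on $\chi$ denoting $x_1$ derivatives, both equations give
$$0\le\chi\lesssim_01,\qquad\tfrac12m_w\le\chi'\lesssim_0m_w,\qquad|\chi'''|\lesssim_0L^2\mathcal Am_w.\tag{4.4}$$
The last bound holds because $\chi'$ has spectrum in $\{|\xi_1|\le(p+1)qL\}$. Moreover, (4.2) gives
$$\int|j_1|\,dx'\lesssim_0L^{2\beta}\mathcal Am_w.\tag{4.5}$$
Here we used $\|w\|_\infty\lesssim_01$ for (K). For (S) we used $|f(w)|\lesssim_0L|w|$, which follows from Bernstein's inequality.

**Step 2: the source term.** Substitute $u=\sum_{\mu\ge N}u^\mu$ in $r$ and expand multilinearly. A monomial of $f$ contributes to $E$ the form
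$$P(g_1\cdots g_k)-(Pg_1)\cdots(Pg_k),\tag{4.6}$$
with conjugations in the case (S). We obtain terms $r_{\vec\mu}$, where $\vec\mu=(\mu_1,\dots,\mu_n)$ and $n_0\le n\le2p$. For each $t$, the expansion converges in $L^1_x$ by continuity of these forms on $H^1$.

Put $\mu_*=\max_j\mu_j$. The terms have three properties.

1. If $\mu_*\le L/(2p)$, then (4.6) vanishes, and so does $r_{\vec\mu}$. Thus nonzero terms have $\mu_*>L/(2p)\ge C_0N$.
2. The spectrum of $r_{\vec\mu}$ lies in $\{|\xi|\le4pL\}$.
3. Write each $P$ as a convolution and apply Leibniz's rule. Then $r_{\vec\mu}$ is a bounded sum of integrals of products of translates of the $u^{\mu_j}$, against time-independent measures of mass $O(1)$. For (K), one factor is differentiated once. For (S), either no factor is differentiated or two distinct factors are differentiated once each. If $d=3$, then either $n=4$, or $n=6$ and there are no derivatives.

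We now apply Lemma 4. For a term of type (I), property 3 and (3.1) give
$$\|r_{\vec\mu}\|_{L^1_{t,x}}\lesssim\mu_*^{-3/4}(1+D)^{2p}.$$
Let $e(t)$ be the sum of the $L^1_x$ norms of these terms. Summing as in Lemma 5,
$$\int_Ie(t)\,dt\lesssim N^{-1/2}(1+D)^{2p}.\tag{4.7}$$

A nonzero term of type (II) has $\mu_*\le40pL$, by property 2. Since $L=\Gamma N$, there are only $O(1)$ such terms. Each has spectrum in $\{L/(20p)\le|\xi|\le4pL\}$. Integration in $x'$ restricts the Fourier transform to $\xi'=0$. Taking the primitive in $x_1$ is then convolution with a kernel of $L^1$ norm $O(L^{-1})$. Hence
$$\Big|\int_{y_1<x_1}r_{\vec\mu}\,dy\Big|\lesssim L^{-1}\mathcal A\int|r_{\vec\mu}|\,dx'\lesssim\sum_j\mathcal Am_{u^{\mu_j}}.\tag{4.8}$$

For the second inequality in (4.8), use property 3. Every piece involved has $H^1$ norm at most $K$ and frequency $O(L)$. There are three cases.

- For (K), bound the product of two undifferentiated factors by the sum of their squares. The others cost $O(L^{1/2})$ in $L^\infty$.
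- For (S) with $d\le2$ or $n=4$, put two factors, including any differentiated ones, in $L^2_{x'}$. The others cost $O(L)$ in total in $L^\infty$.
- For $d=3$ and $n=6$, put two factors in $L^\infty$, at cost $O(L)$, and four in $L^4_{x'}$. Bound two of these four by (4.3), and the other two by $\|g\|_{L^4_{x'}}^2\lesssim m_g$.

Since $\chi_t=-\int j_1\,dx'+\int_{y_1<x_1}r\,dy$, we conclude that
$$|\chi_t|\le C_2L^{2\beta}\mathcal Am_w+C\sum_{N\le\mu\le40pL}\mathcal Am_{u^\mu}+e(t),\tag{4.9}$$
where $C_2$ is independent of $R$.

**Step 3: the weighted identity.** Let $\lambda\ge RL$. Let $v=S(t)\phi$, with $\phi$ as in the definition of $B_\lambda$. For (K), Kato's identity reads
$$\frac d{dt}\int\chi|v|^2=-3\int\chi'|v_x|^2+\int(\chi_t+\chi''')|v|^2.$$
For (S), the corresponding identity is
$$\frac d{dt}\int\chi\operatorname{Im}(\bar v\partial_1v)=2\int\chi'|\partial_1v|^2-\frac12\int\chi'''|v|^2+\int\chi_t\operatorname{Im}(\bar v\partial_1v).$$
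Put $b=2-2\beta\in\{0,1\}$. In both cases, integration over $I$ and (4.4) give
$$\iint m_w|\partial_1v|^2\lesssim_0\lambda^b+\iint|\chi'''||v|^2+\iint|\chi_t||v||\partial_1^bv|.\tag{4.10}$$

Let $B=B_\lambda(w)$. It is finite because $m_w$ is bounded and $I$ is compact. Since $|\xi_1|\ge\lambda/2$ on the spectrum of $\phi$, the supremum of the left side of (4.10) over $\phi$ and over the coordinate is at least $\lambda^2B^2/4$.

Translation invariance and Cauchy–Schwarz give, for any $g$,
$$\iint(\mathcal Am_g)|v||\partial_1^av|\lesssim_0\lambda^aB_\lambda(g)^2,\qquad a=0,1.$$
As $R\ge320p$, (3.3) applies to every $u^\mu$ in (4.9). It gives
$$B_\lambda(u^\mu)^2\lesssim\lambda^{-2\beta+1/5}D^2\le N^{-1/2}D^2.$$
Inserting (4.4), (4.7) and (4.9) in (4.10), we obtain
$$\lambda^2B^2\le C_3\big(L^2+\lambda^bL^{2\beta}\big)B^2+C\lambda^bQ,$$
where $C_3$ is independent of $R$.

Finally, $L^2+\lambda^bL^{2\beta}\le2\lambda^2/R$. Fix $R\ge\max(320p,4C_3)$ and absorb the first term on the right. This proves (4.1). ∎

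## 5. Induction on frequency

For $\theta>0$ define
$$D(N,\theta)=\sup\{\|u\|_{Y_N(I)}:\ I\subset[0,T],\ |I|\le\theta\}.$$
The $V$ norm and $B_\lambda$ are subadditive when an interval is divided into consecutive closed subintervals. Hence
$$D(N,J\theta)\le J\,D(N,\theta)\qquad\text{for integers }J\ge1.\tag{5.1}$$

**Lemma 7.** *We have $D(N,1)\lesssim1$, uniformly in $N\ge3$.*

*Proof.* Let $|I|\le1$. We first show that
$$\|P_{\le1}u\|_V+\sup_{\mu>1}\mu^\alpha\|P_\mu u\|_V\lesssim1.\tag{5.2}$$

For (K), we have $\|\partial_xf(u)\|_2\lesssim1$. Thus $S(-t)P_\mu u$ has total variation $O(1)$ in $L^2$. Each of its increments is $O(\mu^{-1})$ by the $H^1$ bound. The sum of the squared increments is therefore $O(\mu^{-1})$. The same argument applies to $P_{\le1}u$.

For (S), we use the standard subcritical $H^1$ theory [13], [5, Chapter 4]. Solutions in $C(I;H^1)$ are unique, and on intervals of length at most one they satisfy
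$$\|u\|_{L^a(I;W^{1,r})}\le C(f,K,a)\qquad\text{when }\ \frac2a+\frac dr=\frac d2,\quad a>2.$$
By Sobolev embedding, $\|u\|_{L^{p-1}_tL^\infty_x}\lesssim1$. For $d=3$ use $(a,r)=(8/3,4)$, for $d=2$ use $a=p$, and for $d=1$ the $H^1$ bound suffices. Therefore $\|f(u)\|_{L^1_tH^1_x}\lesssim1$, which gives (5.2).

Now sum (2.4) over the $O(\log N)$ components of $P_{\le N}u$. For $\lambda\ge RN$ this gives
$$B_\lambda(P_{\le N}u)\lesssim\lambda^{-\beta+}\log N\lesssim\lambda^{-\beta+1/10}.\qquad∎$$

**Proposition 8.** *For a suitable constant $C$ in the definition of $M(T)$, there is $N\le M(T)$ such that $(N,[0,T])$ is admissible and $\|u\|_{Y_N([0,T])}\lesssim1$.*

*Proof.* Enlarge $C_*$ so that $D(N,1)\le C_*$ for all $N\ge3$. Let $\delta=1/(8p)$, and let $N_0$ be a sufficiently large power of $q$, depending only on $f,d,K$. Define
$$N_j=\Gamma^jN_0,\qquad\theta_0=1,\qquad\theta_{j+1}=\lfloor N_j^\delta\rfloor\,\theta_j.$$
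We have $j+1\le\log N_j$ and $\lfloor N_j^\delta\rfloor\ge N_j^{\delta/2}$. Consequently
$$\log\theta_{j+1}\le(\log N_j)^2,\qquad\log\theta_j\ge\delta j^2/4.$$
In particular, $(N_j,I)$ is admissible whenever $|I|\le\theta_{j+1}$.

We claim that $D(N_j,\theta_j)\le2C_*$ for all $j$. This holds for $j=0$. If it holds for $j$, then (5.1) gives $D(N_j,\theta_{j+1})\le2C_*N_j^\delta$. Proposition 6 then gives
$$D(N_{j+1},\theta_{j+1})\le C_*\big(1+(3C_*)^{2p}N_j^{-1/4}\big)\le2C_*,$$
because $N_0$ is large.

Take the least $j$ with $\theta_j\ge T$. Then $j\lesssim\sqrt{\log(2+T)}$, and $N=N_j$ has the required properties. ∎

## 6. Proofs of the theorems

Let $I=[0,T]$, let $N$ be given by Proposition 8, and write $Y=Y_N(I)$.

### Proof of Theorem 1

Constants may now depend on $s$. By Duhamel's formula and Lemma 5, for $\lambda\ge C_0N$,
$$\lambda^\alpha\|P_\lambda(u-Su_0)\|_V\lesssim\lambda^{-1/2}\tau_{\lambda/(2p)}(u).\tag{6.1}$$
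Hence, for $s\ge1$ and all real $\lambda\ge C_0N$,
$$\tau_\lambda(u)\lesssim\lambda^{\alpha-s}\|u_0\|_{H^s}+\lambda^{-1/2}\tau_{\lambda/(2p)}(u).\tag{6.2}$$
Take $s=1$, and use $\|u\|_Y\lesssim1$ and $\alpha\ge1/2$. This gives $\tau_\lambda(u)\lesssim\lambda^{\alpha-1}$ for $\lambda\ge C_0N$.

Now let $s>1$ and $u_0\in H^s$, and put $y(\lambda)=\lambda^{s-\alpha}\tau_\lambda(u)$. Let $N'\ge2pC_0N$ be a sufficiently large constant multiple of $N$. Then (6.2) gives
$$y(\lambda)\le C\|u_0\|_{H^s}+\tfrac12\,y\big(\lambda/(2p)\big)\qquad\text{for }\lambda\ge N'.$$
On $[N'/(2p),N']$ we already know that $y\lesssim N^{s-1}$. Iteration yields
$$y(\lambda)\lesssim\|u_0\|_{H^s}+N^{s-1}\qquad\text{for }\lambda\ge N'/(2p).\tag{6.3}$$

Returning to (6.1), for $\lambda\ge N'$ we obtain
$$\lambda^s\|P_\lambda(u-Su_0)\|_{L^\infty L^2}\lesssim\lambda^{-1/2}\big(\|u_0\|_{H^s}+N^{s-1}\big).$$
This is summable over the frequencies $\lambda\ge N'$. The lower frequencies of $u-Su_0$ contribute $O(N^{s-1})$ to the $H^s$ norm, by the $H^1$ bound. Since $N\le M(T)$, the theorem follows. ∎

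### Proof of Theorem 2

Let $\partial$ be any coordinate derivative. Since $u_0\in H^\infty$, Theorem 1 and interpolation give $u\in C(I;H^\infty)$. By (3.1) and (6.3), every norm $\|\partial^ju\|_Y$ is finite. For an integer $m\ge0$ define
$$\Phi_m(\sigma)=\sum_{j=0}^m\frac{\sigma^j}{j!}\|\partial^ju\|_Y.$$

Let $N'\ge\max(C_0N,2/\sigma_0)$. For pieces of frequency below $N'$, apply (3.1) $j$ times. For the others, use Duhamel's formula, Leibniz's rule, Lemma 5 and the bound $\|\partial^ju_0\|_{H^1}\le j!\,\sigma_0^{-j}X$. With constants independent of $j$, this gives
$$\frac{\|\partial^ju\|_Y}{j!}\lesssim\frac{(CN')^j}{j!}+\sigma_0^{-j}X+(N')^{-1/2}\sum_{k:\,c_k\ne0}\ \sum_{j_1+\dots+j_k=j}\ \prod_{i=1}^k\frac{\|\partial^{j_i}u\|_Y}{j_i!}.$$
Thus, for $0\le\sigma\le1/N'$,
$$\Phi_m(\sigma)\le C_4(1+X)+C_4(N')^{-1/2}\big(1+\Phi_m(\sigma)\big)^p.$$
Here $C_4$ is independent of $m$ and $N'$, and we may assume $C_4\ge\Phi_m(0)=\|u\|_Y$.

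Choose $N'=C_5N$, with $C_5$ sufficiently large in terms of $f,d,K,\sigma_0,X$. Continuity in $\sigma$ then gives $\Phi_m(1/N')\le2C_4(1+X)$ for every $m$.

Since $\|v\|_{L^\infty L^2}\lesssim\|v\|_Y$, letting $m\to\infty$ yields
$$\sup_{0\le t\le T}\|e^{|\partial|/N'}u(t)\|_2\lesssim1+X$$
for each coordinate derivative. Finally, $e^{|\xi|/(2N')}\le\sum_ie^{|\xi_i|/N'}$ because $d\le3$, and $N'\le C_5M(T)$. ∎

## References

1. J. Bourgain, *On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE*, Internat. Math. Res. Notices (1996), 277–304.
2. J. Bourgain, *On growth of Sobolev norms in linear Schrödinger equations with smooth time dependent potential*, J. Anal. Math. 77 (1999).
3. J. Bourgain, *Problems in Hamiltonian PDE's*, Geom. Funct. Anal., Special Volume (2000).
4. J. Bona, Z. Grujić, H. Kalisch, *Algebraic lower bounds for the uniform radius of spatial analyticity for the generalized KdV equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005), 783–797.
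5. T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, 2003.
6. J. Colliander, J.-M. Delort, C. Kenig, G. Staffilani, *Bilinear estimates and applications to 2D NLS*, Trans. Amer. Math. Soc. 353 (2001), 3307–3325.
7. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).
8. M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).
9. M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, Forum Math. Pi 11 (2023).
10. P. Isaza, F. Linares, G. Ponce, *On the propagation of regularity and decay of solutions to the $k$-generalized Korteweg–de Vries equation*, Comm. Partial Differential Equations 40 (2015).
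11. A. Kapetanios, J. L. Rodrigo, V. Sohinger, *Bounds on the growth of high Sobolev norms of solutions to the fractional nonlinear Schrödinger equation on $\mathbb R^2$ and $\mathbb R^3$*, arXiv:2606.14384.
12. T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983).
13. T. Kato, *On nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Phys. Théor. 46 (1987).
14. C. Kenig, F. Linares, G. Ponce, L. Vega, *On the regularity of solutions to the $k$-generalized Korteweg–de Vries equation*, Proc. Amer. Math. Soc. 146 (2018).
15. C. Kenig, G. Ponce, L. Vega, *Oscillatory integrals and regularity of dispersive equations*, Indiana Univ. Math. J. 40 (1991).
16. F. Planchon, N. Tzvetkov, N. Visciglia, *Growth of Sobolev norms for 2d NLS with harmonic potential*, Rev. Mat. Iberoam. 39 (2023), 1405–1436.
17. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
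18. G. Staffilani, *On the growth of high Sobolev norms of solutions for KdV and Schrödinger equations*, Duke Math. J. 86 (1997), 109–142.
19. S. Selberg, A. Tesfahun, *On the radius of spatial analyticity for the quartic generalized KdV equation*, arXiv:1706.05943.
20. Q. Su, Z. Zhao, *Global well-posedness and scattering for the three-dimensional defocusing cubic Schrödinger equation in $H^s$, $s>1/2$*, arXiv:2609.24830.
21. T. Tao, *Two remarks on the generalised Korteweg–de Vries equation*, Discrete Contin. Dyn. Syst. 18 (2007).
22. M. Baldasso, S. Correia, *Nonlinear smoothing implies improved lower bounds on the radius of spatial analyticity for nonlinear dispersive equations*, arXiv:2507.13083.
23. B. Dodson, *Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schrödinger equation when $d\ge3$*, J. Amer. Math. Soc. 25 (2012).
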